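\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}_{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
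\newtheorem{expl}{Example}
\newtheorem{rmk}{Remark}
\newtheorem*{nota}{Notation}

\title{Certain K3 surfaces over $\Q$ satisfy weak approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.}
We construct one-parameter families of K3 surfaces over $\Q$ in which, for a positive proportion of the parameters, the orbit of one rational point under the automorphism group is dense in the adelic points. These surfaces satisfy weak approximation, and hence Skorobogatov's conjecture. This goes beyond a result of Konstantinou, Navone, and Spencer \cite[Theorem 1.4]{kns}, who found a K3 surface whose rational points are dense at each prime separately.

\section{Introduction}

The problem of {\em weak approximation} is to decide whether solutions of a system of equations in finitely many completions of $\Q$ can be approximated simultaneously by a rational solution. On the projective line this is essentially the Chinese remainder theorem.

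\begin{defn}
A smooth projective variety $X/\Q$ with a rational point {\em satisfies weak approximation} if $X(\Q)$ is dense in $X(\Ad)=X(\R)\times\prod_p X(\Q_p)$.
\end{defn}

The closure of $X(\Q)$ always lies in the Brauer--Manin set $X(\Ad)^{\rm Br}$, which for a K3 surface can be smaller than $X(\Ad)$ \cite{wittenberg}. Skorobogatov proposed that there is no further obstruction:

\begin{conj}\label{conj:sko}\cite{sko}
If $X$ is a K3 surface over $\Q$, then $X(\Q)$ is dense in $X(\Ad)^{\rm Br}$.
\end{conj}

We know of no K3 surface over $\Q$ with a rational point for which this has been proved. Its analogue over global fields of characteristic $2$ is false \cite{valloni}. Weaker statements are known: potential density for elliptic K3 surfaces \cite{bt}, the potential Hilbert property when there are two elliptic fibrations \cite{gm}, and $2$-adic density on three diagonal quartics \cite{sd}. The closest results are the following.

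\begin{thm}\cite{pannekoek}
For each prime $p$ there are infinitely many K3 surfaces $X/\Q$ with $X(\Q)$ dense in $X(\Q_p)$. There is one for which this holds for all $p>7$ with $p\equiv3\bmod4$.
\end{thm}

\begin{thm}\label{thm:kns}\cite[Theorems 1.2--1.4]{kns}
Let $E/\Q$ be an elliptic curve and let $X$ be the Kummer surface of $E\times E$.
\begin{enumerate}
\item If $E$ has no complex multiplication and $E(\Q)[2]\ne0$, then $X(\Q)$ is dense in $X(\Q_p)$ for all large $p$.
\item If $E$ has no complex multiplication and $E(\Q)[2]=0$, then $X(\Q)$ is dense in $\prod_{p\in S}X(\Q_p)$ for some infinite set of primes $S$.
\item If $E$ is $y^2=x^3-x$, then $X(\Q)$ is dense in $X(\Q_p)$ for every $p$.
\end{enumerate}
\end{thm}

These theorems are proved by finding twists of an elliptic curve with dense rational points. It is difficult to treat an arbitrary finite set of primes in this way.

\begin{expl}
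Let $E/\Q$ be an elliptic curve. There are infinitely many $p$ for which $\#E(\F_p)$ is even. If $S$ contains enough of them, the finitely generated group $E(\Q)$ cannot be dense in $\prod_{p\in S}E(\Q_p)$.
\end{expl}

We will instead move points by translations along two elliptic fibrations in turn. This requires control of every orbit at every prime, including the small and the bad ones. The following surfaces allow it.

\begin{nota}
For $a=(a_1,a_2,a_3,a_4)$, let $s_i$ be the $i$th elementary symmetric function of $a_1^2,\dots,a_4^2$. Put
$$d=a_1a_2a_3a_4,\quad \alpha=-\frac{s_1}{2},\quad \beta=\frac{s_1d-s_3}{4},\quad e=\frac{\alpha^2+2d-s_2}{4},$$
and let $R(x)=x(x-d)(x-e)$.
\end{nota}

\begin{defn}
Let $X_\la$ be the minimal smooth projective model of the surface in affine $(u,v,y)$-space given by
\begin{equation}\label{eqn:X}
y^2+y(t^2+\alpha x+\beta)=R(x),\qquad\text{where } t=u+v,\quad x=\la+uv.
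\end{equation}
\end{defn}

Our main result is as follows.

\begin{thm}\label{thm:main}
There is a nonzero polynomial $\Phi\in\Z[a_1,\dots,a_4]$ with the following property. Let $a\in\Z^4$ satisfy $\Phi(a)\ne0$ and
\begin{equation}\label{eqn:cong}
a_1,a_2\text{ are odd and coprime},\qquad a_3\equiv6\bmod36,\qquad a_4\text{ is even}.
\end{equation}
Then, for a set of $\la\in\Q$ of positive lower density when ordered by height, $X_\la$ is a K3 surface with a rational point whose orbit under $\Aut(X_\la/\Q)$ is dense in $X_\la(\Ad)$.
\end{thm}

The vectors satisfying (\ref{eqn:cong}) are Zariski dense, so suitable $a$ exist. We will deduce:

\begin{cor}\label{cor:main}
There are infinitely many K3 surfaces over $\Q$, pairwise nonisomorphic over $\CC$, that satisfy weak approximation. In particular Conjecture \ref{conj:sko} holds for them.
\end{cor}

\begin{rmk}
Both statements are unconditional. The conditions on $\la$ are listed in Theorem \ref{thm:criterion}. We have not computed $\Phi$, so we do not give a numerical example.
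\end{rmk}

Our proof uses in an essential way that the completions of $\Q$ have prime residue fields, and so it leaves the following open.

\begin{quest}
Does every number field admit a K3 surface satisfying weak approximation?
\end{quest}

Here is an outline of the proof. The functions $u,v$ define elliptic fibrations on $X_\la$ of rank at least $7$. Their sections come from a cubic surface, which belongs to a subfamily of Shioda's family of type $E_6$ \cite{shioda-weyl}. Both fibrations have a fibre of type $IV$ at infinity, and these two fibres share a component $C$. Near them the translations generate pro-$p$ groups, whose orbits we can describe exactly for every $p$. Additive reduction is put to a similar use in \cite{pannekoek}.

It remains to deal with $p$-adic points that are far from infinity. If $p$ divides the denominator of $\la$ exactly once there are none, and we arrange this for all small $p$. For large $p$ we show that such points can be moved to infinity. The plan here is that of Bourgain, Gamburd, and Sarnak for the Markoff surface \cite{bgs}: bounded orbits are excluded in characteristic $0$, intermediate ones by Stepanov's method, and large ones by Weil's bound. We need an elliptic analogue of estimates of Heath-Brown--Konyagin \cite{hbk} and Corvaja--Zannier \cite{cz}. It shows that cosets of size $M$ in one fibration spread over about $M^{4/3}$ fibres of the other. A counting argument of Gupta and Murty \cite{gupta-murty} shows that only $O(M^{9/7})$ fibres have cosets this small. Since $9/7<4/3$, there are no exceptional large primes.

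Finally we combine the places, keeping the coordinates already treated on $C$ while we move the next one. Two devices in this step are used by Logan and Patashnick \cite{lp} for the $\F_p$-points of Kummer surfaces. Translations act with order $p$ on the components of an additive fibre, which separates $p$ from other primes; and the stabilizer of a rational curve acts on it through $\PSL_2(\Z)$. The first device also appears in work of Meiri and Puder \cite{mp}.

\section{Geometry and automorphisms of the surfaces}

We first work over a field of characteristic not $2$ or $3$. Put
$$F(t,x)=(t^2+\alpha x+\beta)^2+4R(x).$$
We assume that the $a_j^2$ are distinct and nonzero and that the projective quartic $F=0$ is smooth. Let $Y\subset\P^3$, with coordinates $(t:x:y:z)$, be the cubic surface
$$y^2z+y(t^2+\alpha xz+\beta z^2)=x(x-dz)(x-ez).$$
Its affine part is $w^2=F(t,x)$, where $w=2y+t^2+\alpha x+\beta$. The plane $z=0$ cuts out the curve $yt^2=x^3$, whose cusp $q=(0:0:1:0)$ is a smooth point of $Y$. Thus $Y$ is smooth and no line of $Y$ passes through $q$.

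\begin{lem}\label{lem:lines}
Put $b_r=(d+\alpha r^2+r^4)/2$. Then $Y$ contains the $11$ lines
\begin{align*}
K_c&:\ x=c,\quad y=0 &&(c=0,d,e),\\
L_r&:\ x=rt+b_r,\quad y=r^2(x-e) &&(r=\pm a_1,\dots,\pm a_4),
\end{align*}
and their classes span a subgroup of rank $7$ in $\Pic Y$.
\end{lem}

\begin{proof}
Substitute $y=r^2(x-e)$ and $t=(x-b_r)/r$ and divide by $x-e$. The terms in $x^2$ and $x$ cancel, leaving $b_r^2-er^4+\beta r^2$. This vanishes because
$$(d+\alpha\zeta+\zeta^2)^2-4e\zeta^2+4\beta\zeta=\prod_j(\zeta-a_j^2).$$
The planes $y=\zeta(x-e)$ through $K_e$ define a conic bundle. The other ten lines are the components of its five singular fibres, at $\zeta=0,a_1^2,\dots,a_4^2$. They span a group of rank $6$ orthogonal to the fibre class, and $K_e$ is not orthogonal to that class.
\end{proof}

By a {\em slice} we mean the plane cubic $E$ cut out on $Y$ by a plane $x=ut+mz$. Its affine equation is $w^2=F(t,ut+m)$, and the right side is a monic quartic. So $E$ is integral or is the union of a line and a smooth conic. The plane $z=0$ cuts out on $E$ the divisor $2q+q'$, where $q'=(1:u:u^3:0)$, and both points are smooth. Recall that the group $\Pic^0E$ of classes of degree $0$ on each component acts simply transitively on the smooth points of $E$ in any one component.

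\begin{defn}
Let $h=K_0+K_d+K_e$ be the hyperplane class. Let $\Lambda\subset\Pic Y\oplus\Z q$ be generated by
$$K_d-K_0,\quad K_e-K_0,\quad L_r-K_0,\quad h-3q.$$
It has rank $7$, and hence finite index in the group of classes of total degree $0$. Its elements restrict to divisor classes on every slice $E$. Let $H_E\subset\Pic^0E$ be the image of those that have degree $0$ on each component of $E$.
\end{defn}

\begin{nota}
Given $\la$, write $E_u$ for the slice $x=ut+(\la-u^2)z$, and $H_u$ for $H_{E_u}$. The affine part of $E_u$ is the fibre of (\ref{eqn:X}) over $u$. Put $f(u,v)=F(u+v,\la+uv)$. Then $f(u,u)=g(u^2)$, where
$$g(s)=(4s+\alpha(\la+s)+\beta)^2+4R(\la+s)$$
is a cubic with leading coefficient $4$. Let $\Delta_3(\la)=g(0)$, and let $\Delta_4(\la)$ be the discriminant of $g$. Writing $g=((\alpha+4)x+\beta-4\la)^2+4R(x)$ with $x=\la+s$, one sees that $\Delta_3,\Delta_4$ have degrees $3,4$ and leading coefficients $4$ and $-2^{12}3^3$.
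\end{nota}

\begin{prop}\label{prop:k3}
Suppose that (\ref{eqn:X}) has at worst ordinary double points. Then $X_\la$ is a K3 surface and $u,v$ are elliptic fibrations on it. The fibre $u=\infty$ has type $IV$.
\end{prop}

\begin{proof}
The polynomial $f$ is monic of degree $4$ in each variable. So the curve $f=0$ in $\P^1\times\P^1$ has bidegree $(4,4)$ and meets the boundary only at $(\infty,\infty)$. There it has a node, with leading term $4u^{-1}v^{-1}$. Hence the minimal resolution of the double cover $w^2=f$ is a K3 surface.

Put $\xi=1/u$, $\mu=\la\xi$, and $(U:V:W)=(\xi^2y:v:1)$. Then $E_u$ becomes
\begin{multline}\label{eqn:model}
WU^2+U\big((W+\xi V)^2+\alpha\xi(V+\mu W)W+\beta\xi^2W^2\big)\\
=\xi\prod_{c=0,d,e}\big(V+(\mu-c\xi)W\big).
\end{multline}
At $\xi=0$ this is the union of the three concurrent lines
$$A:U=0,\qquad A':U+W=0,\qquad C:W=0.$$
The total space is smooth at their common point because of the term $\xi V^3$. So (\ref{eqn:model}) is the relatively minimal model near $u=\infty$.
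\end{proof}

\subsection{Rational curves and automorphisms}

The points $q,q'$ give sections of $u$. In the model (\ref{eqn:model}) they are $(1:0:0)$ and $(1:\xi:0)$. The lines give further sections:
\begin{equation}\label{eqn:sections}
\begin{aligned}
K_c&:\quad v+\mu=c\xi, &&U=0,\\
L_r&:\quad v+\mu=r\,\frac{1+(b_r/r-\mu)\xi}{1-r\xi},\quad &&U=r^2\xi(v+\mu-e\xi),
\end{aligned}
\end{equation}
where $W=1$. At $\xi=0$ these meet $A$, at $v=0$ and $v=r$ respectively.

\begin{defn}
Write $P\circ Q$ for the third point of a plane cubic on the line $PQ$. We define birational self-maps, and hence automorphisms, of $X=X_\la$ as follows:
\begin{itemize}
\item $\sigma$ exchanges $u$ and $v$;
\item $\iota$ takes $w$ to $-w$;
\item $\tau_D$, for $D\in\Lambda$, is translation by $D$ on each $E_u$;
\item $\kappa$ takes $P\in E_u$ to $P\circ P_0$, where $P_0=K_0\cap E_u$.
\end{itemize}
Let $\Gamma$ be the group they generate. Let $\Gamma_0$ be generated by $\sigma$ and the $\tau_D$, and let $\Gamma_1\subset\Gamma_0$ be generated by the $\tau_D$ and the $\sigma\tau_D\sigma$.
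\end{defn}

We use the coordinate $\theta=V/U=u^2v/y$ on $C$, and write $o_0,o_\infty$ for the points $\theta=0,\infty$. Thus $o_\infty$ is the triple point of the fibre $u=\infty$, and the sections $q,q'$ pass through $o_0$.

\begin{lem}\label{lem:C}
The group $\Gamma_0$ preserves $C$, and $\sigma$ acts on it by $\theta\mapsto1/\theta$. Translation by $L_r-K_0$ acts by $\theta\mapsto\theta-r$, and the other generators of $\Lambda$ act trivially. The curve $q$ is in the $\Gamma$-orbit of $C$.
\end{lem}

\begin{proof}
The curve $C$ is the only one on which $u=v=\infty$, so $\sigma$ preserves it. To first order along $C$, equation (\ref{eqn:model}) reads $WU^2=\xi V^3$. Therefore $\theta\cdot\sigma^*\theta=(uv)^3/y^2=1$ on $C$.

The line $V=\theta U+cW$ meets $A$ at $v=c$, meets $A'$ at $v=c-\theta$, and meets $C$ at $\theta$. Translation by $L_r-K_0$ is $P\mapsto(P\circ P_r)\circ P_0$, where $P_r=L_r\cap E_u$. It thus takes $\theta$ to $\theta-r$. Each other generator is the difference of two sections that agree at $\xi=0$; note that $h-3q$ restricts to $q'-q$.

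Finally $\kappa(C)=A'$ and $\iota(A')=A$, while $\sigma(A\cup A')=q\cup q'$.
\end{proof}

We need some properties of the fibration to hold for every $\la$, and modulo every large prime.

\begin{defn}\label{def:admissible}
Let $k$ be algebraically closed of characteristic not $2$ or $3$, and let $N\ge1$. We call $a\in k^4$ {\em $N$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The $a_j^2$ are distinct and nonzero, $b_{a_1}+a_1^2\ne b_{a_2}+a_2^2$, the quartic $F=0$ is smooth, and neither $\Delta_3$ nor $\Delta_4$ has a repeated root.
\item[(A2)] For all $\la\in k$, the surface (\ref{eqn:X}) has at worst ordinary double points. The singular fibres of $X_\la$ over finite $u$ have types $I_1,I_2,II$, or $III$, and at least one has type $I_1$.
\item[(A3)] For all $\la\in k$, the group $\Lambda$ injects into the Mordell--Weil group of $u$.
\item[(A4)] For every slice $E$, the group $H_E$ has more than $N$ elements.
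\end{enumerate}
\end{defn}

\begin{prop}\label{prop:admissible}
For each $N$ there is a nonzero $\Phi_N\in\Z[a_1,\dots,a_4]$ such that, for all $k$ as above, every $a\in k^4$ with $\Phi_N(a)\ne0$ is $N$-admissible.
\end{prop}

The proof is in Section \ref{app}. The next lemma is used both there and in Section \ref{sec:modp}.

\begin{lem}\label{lem:heights}
Assume (A1) and (A2), and take $q$ as zero section. The height pairing has values in $\frac16\Z$, and every torsion section is killed by $6$. The generators of $\Lambda$ have height at most $16$, and $q'$ has height at most $6$. A section $P\ne q$ satisfies $(P\cdot q)\le\frac12\langle P,P\rangle+1$.
\end{lem}

\begin{proof}
We use Shioda's formulas for the height pairing \cite[Theorem 8.6]{shioda}. In particular, for $P\ne q$,
$$\langle P,P\rangle=4+2(P\cdot q)-\sum{\rm contr}(P).$$
The local terms of the pairing lie in $\frac13\Z$ at infinity and in $\frac12\Z$ at the other reducible fibres. There are at most $10$ of the latter, so $0\le\sum{\rm contr}(P)<6$. A nonzero section of the form $6P$ has no local terms, and so has positive height. The sections (\ref{eqn:sections}) are disjoint from $q$, so have height at most $4$, and $(q'\cdot q)=1$. All the assertions follow.
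\end{proof}

\subsection{Actions near the fibres of type $IV$}\label{sec:sheets}

In this subsection $a\in\Z^4$ satisfies (\ref{eqn:cong}), (A1) and (A2), and $\la\in\Q$. Then $s_1\equiv2$, $s_2\equiv1$, and $s_3\equiv d\equiv0\bmod4$. It follows that $\alpha$ is an odd integer and that $\beta,e$ are integers. So is $b_r/r=(d/r+r(\alpha+r^2))/2$.

Since $a_1,a_2$ are coprime, Lemma \ref{lem:C} shows that the $\tau_D$ act on $C$ as the group $\theta\mapsto\theta+\Z$. Hence $\Gamma_1$ acts on $C$ through $\PSL_2(\Z)$, and is transitive on $C(\Q)$.

\begin{nota}
Let $p$ be a prime with $|\la|\le p$, where $|\cdot|=|\cdot|_p$. We divide $X(\Q_p)$ into four open and closed sets:
\begin{align*}
\cA&=\{|u|>1,\ |v|\le1\}, & \cB&=\{|u|\le1,\ |v|>1\},\\
\cC&=\{|u|>1,\ |v|>1\}, & \cD&=\{|u|\le1,\ |v|\le1\}.
\end{align*}
A local point is {\em general} if it lies on no curve defined over $\Q$. The general points are dense by Baire's theorem, and $\Gamma$ preserves them.
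\end{nota}

\begin{defn}
Let $u\in\Q_p$, with $|u|>1$ and $E_u$ smooth. Then $\xi\in p\Z_p$ and $\mu\in\Z_p$, so (\ref{eqn:model}) reduces mod $p$ to $A\cup A'\cup C$. The {\em sheets} $E_u[A]$, $E_u[A']$, $E_u[C]$ are the sets of $\Q_p$-points that reduce to a point of the indicated line other than the triple point. Their images under $\sigma$ are called {\em $v$-sheets}.
\end{defn}

By Hensel's lemma, $v$ identifies each of $E_u[A]$ and $E_u[A']$ with $\Z_p$. Their union is $\cA\cap E_u(\Q_p)$.

\begin{lem}\label{lem:sheets}
The closure of the image of $\Lambda$ in $(\Pic^0E_u)(\Q_p)$ is a pro-$p$ group, and each of the three sheets is an orbit of this group.
\end{lem}

\begin{proof}
If $P,Q$ lie on different sheets, the line through their reductions misses the triple point. Hence $P\circ Q$ lies on the third sheet. Primitive coordinates for it are given by polynomials over $\Z_p$ in primitive coordinates for $P$ and $Q$. For $P,P',P''\in E_u[A]$ and $Q\in E_u[A']$ we have
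$$P+P'-P''=(P'\circ Q)\circ\big(P\circ(P''\circ Q)\big),$$
and every chord here joins different sheets. Take $P_0$ as origin and $\rho=v+\mu$ as coordinate on $G=E_u[A]$. It follows that $G$ is a subgroup, that its translations are given by convergent power series in $\rho$ over $\Z_p$, and that the classes of $\rho$ mod $p^i$ are the cosets of a subgroup $G_i$. So $G$ is pro-$p$. The other two sheets have the form $Q\circ G$, so they are cosets of $G$.

Each generator of $\Lambda$ is the difference of two points on one sheet, so $\Lambda$ maps into $G$. We must show that its image is dense.

On $G$ we can solve (\ref{eqn:model}), with $W=1$, for $U$ as a power series in $\xi$ without constant term. The coefficient of $\xi^i$ is a polynomial in $\Z_p[\rho]$ of degree at most $3i$. The invariant differential is therefore
$$\frac{dv}{2U+(1+\xi v)^2+\alpha\xi\rho+\beta\xi^2}=\Big(1+\sum_{n\ge0}c_n\rho^n\Big)d\rho,\qquad \ord_pc_n\ge\max(1,n/3).$$
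Its integral $\log\rho=\rho\big(1+\sum c_n\rho^n/(n+1)\big)$ converges on the closed unit disc. It is a homomorphism on $G$, since a translation changes it by a power series with zero derivative. The bounds on $c_n$ give $|\log\rho|=|\rho|$ on $G_1$, and on all of $G$ if $p\ge5$.

So any point with $\ord_p\rho=1$ topologically generates $G_1$. If $p\ge5$, any point with $\ord_p\rho=0$ topologically generates $G$. By (\ref{eqn:sections}), the point on $L_r$ has $\ord_p\rho=\ord_pr$. One of $a_1,a_2$ is a unit, and $\ord_pa_3=1$ for $p=2,3$. This proves the density.
\end{proof}

\begin{lem}\label{lem:cover}
A general point with $1<|u|\le|v|$ lies on $E_u[C]$, and every sheet $E_u[C]$ has a point with $|u|=|v|$. If $|\la|=p$, then $\cD$ is empty.
\end{lem}

\begin{proof}
Suppose that $1<|u|\le|v|$. Then $|R(x)|=|uv|^3$ and $|t^2+\alpha x+\beta|\le|v|^2$. If $|y|<|u^2v|$, both terms on the left of (\ref{eqn:X}) would be smaller than $|uv|^3$. Hence $|U|\ge|V|>|W|$, as required. Next, at a point of $E_u[C]$ with $|U|=|V|=1$, equation (\ref{eqn:model}) gives $|W|=|\xi|$, that is, $|v|=|u|$.

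Finally, let $|\la|=p$ and $u,v\in\Z_p$. Then $|R(x)|=p^3$ and $|t^2+\alpha x+\beta|\le p$. This forces $|y|=p^{3/2}$, which is impossible.
\end{proof}

\subsection{Actions on the points mod $p$}\label{sec:modp}

All implied constants in this subsection are absolute. In the first three lemmas $p\ge5$, the vector $a\in\F_p^4$ satisfies (A1)--(A3) over $\overline\F_p$, and $\la\in\F_p$ is arbitrary. The Euler number of $X_\la$ is $24$, so at most $20$ of the $E_u$ are singular.

\begin{lem}\label{lem:few-small}
The number of $u\in\F_p$ with $E_u$ smooth and $\#H_u\le M$ is $O(M^{9/7})$.
\end{lem}

\begin{proof}
We argue as in \cite{gupta-murty}. Fix a basis of $\Lambda$. If $\#H_u\le M$, then by the pigeonhole principle some nonzero $D\in\Lambda$, with coordinates at most $M^{1/7}$ in absolute value, is trivial on $E_u$. There are $O(M)$ such $D$. Each gives a nonzero section of height $O(M^{2/7})$, which by Lemma \ref{lem:heights} meets the zero section $O(M^{2/7})$ times.
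\end{proof}

\begin{lem}\label{lem:monodromy}
Let $E$ be the generic fibre over $\overline\F_p(u)$. If $n$ is squarefree and prime to $p$, the Galois group acts on $E[n]$ as $\SL_2(\Z/n\Z)$. If $\ell\ge7$ is a prime other than $p$, it acts on the affine plane $\ell^{-1}(q')$ as $\F_\ell^2\rtimes\SL_2(\F_\ell)$.
\end{lem}

\begin{proof}
Inertia at an $I_1$ fibre supplies an element that is a transvection modulo every $\ell\ne p$. Inertia at infinity acts with order $3$ on $E[2]$, which settles $n=2$.

For an odd prime $\ell$ it suffices to show that no line in $E[\ell]$ is invariant, since two transvections with different axes generate $\SL_2(\F_\ell)$. An invariant line would give an $\ell$-isogenous curve $E'$. The two maps $X_0(\ell)\to X(1)$ have the same degree, so $\deg j(E')=\deg j(E)>0$. At a pole of $j(E)$ of order $m$, the function $j(E')$ has a pole of order $\ell m$ or $m/\ell$. By (A2) we have $m\le2$, so the order is always $\ell m$. This is a contradiction.

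For general $n$, the $(n/\ell)$th power of our transvection lies in the factor $\SL_2(\F_\ell)$, and its conjugates generate that factor.

The group acting on $\ell^{-1}(q')$ contains all translations or only the trivial one. In the second case the lift of $-1$ is central, so its unique fixed point is rational and $q'$ is divisible by $\ell$. But $0<\langle q',q'\rangle\le6<\ell^2/6$, contradicting Lemma \ref{lem:heights}.
\end{proof}

The next sieve is also of the kind used in \cite{gupta-murty}; compare \cite[Sections 4--6]{kns}.

\begin{lem}\label{lem:many-full}
There is an absolute constant $\delta>0$ such that, if $p$ exceeds an absolute constant, there are at least $\delta p$ values $u\in\F_p$ with $E_u$ smooth and $H_u=E_u(\F_p)$.
\end{lem}

\begin{proof}
Let $I_u$ be the index of $H_u$, and fix $\ell_0\ge7$. We consider the primes $\ell$ that may divide $I_u$ in three ranges.

Among the matrices in ${\rm GL}_2(\F_\ell)$ of determinant $p$, the proportion with eigenvalue $1$ is $2/3$ for $\ell=2$ and at most $1/(\ell-1)$ otherwise. Apply Lemma \ref{lem:monodromy} and the Chebotarev theorem for function fields \cite[Proposition 6.4.8]{fj} to the product of the primes $\ell\le\ell_0$. The cover is tame for large $p$ and has at most $21$ branch points, so its genus is bounded in terms of $\ell_0$. By Mertens' theorem, at least
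$$c\,p/\log\ell_0-O_{\ell_0}(\sqrt p)$$
smooth fibres have order divisible by no $\ell\le\ell_0$. Here $c>0$ is absolute.

Now let $\ell_0<\ell\le p^{0.23}$. The nonconstant affine functions $\ell^{-1}(q')\to\F_\ell$ define a cover of the $u$-line of degree $\ell^3-\ell<p$. It is geometrically irreducible by Lemma \ref{lem:monodromy}, and has genus $O(\ell^3)$. Suppose that $\ell\mid I_u$. Then a nonzero linear form on
$$E_u(\F_p)/\ell\cong E_u[\ell]/({\rm Fr}-1)E_u[\ell]$$
kills $q'$, whose class on the right is ${\rm Fr}(Q)-Q$ for any $Q\in\ell^{-1}(q')$. So Frobenius fixes a nonconstant affine function, and hence at least $\ell(\ell-1)$ of them. By Weil's bound there are at most $p/(\ell(\ell-1))+O(\ell\sqrt p)$ such $u$. The sum over this range of $\ell$ is at most $p/\ell_0+O(p^{0.96})$.

If $I_u>p^{0.23}$, then $\#H_u\le2p^{0.77}$. By Lemma \ref{lem:few-small} this happens for $O(p^{0.99})$ values of $u$. It remains to choose $\ell_0$ with $c/\log\ell_0>1/\ell_0$.
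\end{proof}

Part (2) of the next lemma is the elliptic analogue of the estimates of \cite{hbk,cz}. For Stepanov's method in terms of vector fields, see also \cite{tao}.

\begin{lem}\label{lem:cosets}
Let $p$ be odd. For $i=1,2$ let $E_i/\F_p$ be an elliptic curve with a map $v_i:E_i\to\P^1$ of degree $2$, and suppose that the two branch loci are disjoint. Let $\Xi_i\subset E_i(\F_p)$ be a coset of a subgroup $H_i$, with $M\le\#H_i\le2M$. Then the number $\nu$ of pairs in $\Xi_1\times\Xi_2$ with $v_1=v_2$ satisfies
\begin{enumerate}
\item[(1)] $\nu=\#H_1\,\#H_2/p+O(\sqrt p)$;
\item[(2)] $\nu\ll M^{2/3}+M^2/p$.
\end{enumerate}
\end{lem}

\begin{proof}
Two connected separable covers of $\P^1$ with disjoint branch loci have a smooth connected fibre product, because $\P^1$ is simply connected. In particular $B=E_1\times_{\P^1}E_2$ is smooth and geometrically connected. Its genus is $5$.

(1) Let $I_i$ be the index of $H_i$. The map $1-{\rm Fr}$, followed by a translation, induces an \'etale cover $E_i/H_i\to E_i$ of degree $I_i$. Its rational points map $I_i$-to-one onto $\Xi_i$. The fibre product of these two curves over $\P^1$ is geometrically connected, has genus $4I_1I_2+1$, and has $I_1I_2\nu$ rational points. Now apply Weil's bound to it and to the $E_i$.

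(2) Put $b=\lfloor\min(M^{1/3}/2,\ p/(10M))\rfloor$. If $b<2$, the trivial bound $\nu\le4M$ suffices. Otherwise we show that $\nu\ll M/b$. Put $c=2b^2+4$ and $j_0=\lfloor b^2/2\rfloor$. Then
$$j_0<c\le3b^2<M,\qquad c+8bM<p.$$

Work over $\overline\F_p$. Let $J_i=E_i/H_i$, with the image of $\Xi_i$ as origin, and let $\varphi:B\to J=J_1\times J_2$ be the natural map. Then $\nu=\#\varphi^{-1}(0)$. The threefold $B\times J$ is the disjoint union of the {\em leaves}
$$B_z=\{(P,\varphi(P)+z):P\in B\},\qquad z\in J.$$
Let $\partial$ denote the lift, tangent to the leaves, of a nonvanishing local vector field on $B$.

Let $\eta_0,\eta_1,\eta_2$ be the pullbacks of the classes of a point on $B,J_1,J_2$, and put $\eta=\eta_1+\eta_2$. These classes are nef, and
$$\eta_0^2=0,\qquad\eta^3=0,\qquad\eta_0\eta^2=2,\qquad4M\le\eta\cdot B_z\le8M.$$
Let $\cL$ be an exterior product of line bundles of degrees $c,b,b$ on $B,J_1,J_2$, and call the first factor $\cL_0$. Then $h^0(\cL)=(c-4)b^2=2b^4$.

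If the derivatives $\partial^i\Psi$ of a section $\Psi$ vanish on $B\times\{0\}$ for $i<j$, then $\partial^j\Psi$ defines a section of $\cL_0\otimes\omega_B^j$ on that curve. Since
$$\sum_{j<j_0}h^0(\cL_0\otimes\omega_B^j)=\sum_{j<j_0}(2b^2+8j)<2b^4,$$
there is a section $\Psi\ne0$ whose derivatives of order less than $j_0$ all vanish on $B\times\{0\}$. Its restriction to $B_0$ vanishes to order at least $j_0$ at $\nu$ points. If this restriction is nonzero, then $\nu j_0\le c+8bM$ and we are done.

Suppose instead that $B_0$ lies in a component $\Theta$ of the divisor of $\Psi$, of multiplicity $m$ and with local equation $\vartheta$. As $\Theta$ dominates $B$, we have
$$m\le m\,\Theta\cdot\eta\cdot\eta_0\le\cL\cdot\eta\cdot\eta_0=2b<p.$$
There are two cases.

Assume that $\vartheta\nmid\partial\vartheta$. Then $\partial^m\Psi$ defines a section of $\cL\otimes\omega_B^m$ on $\Theta$. It is nonzero, being generically a unit times $m!(\partial\vartheta)^m$. It vanishes on $B_0$, because $\Psi$ vanishes on this leaf. Therefore
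$$4M\le\eta\cdot(\cL+8m\eta_0)\cdot\Theta\le\eta\cdot(\cL+8m\eta_0)\cdot\cL=2b(2c+8m)\le28b^3.$$
This contradicts $b^3\le M/8$.

Assume that $\vartheta\mid\partial\vartheta$. On a general leaf, every zero of $\vartheta$ then has order divisible by $p$. But $\Theta\cdot B_z\le\cL\cdot B_z\le c+8bM<p$, so $\Theta$ misses the general leaf. Hence $\Theta$ is the union of the $B_z$ for $z$ in a curve $\Theta'\subset J$. For general $z$ this gives
$$\Theta'\cdot\varphi_*B=\Theta\cdot(B\times\{z\})\le\cL\cdot(B\times\{z\})=c.$$
Now $B\subset E_1\times E_2$ is the pullback of the diagonal of $\P^1\times\P^1$, so $\varphi_*B$ is numerically equivalent to $2\#H_1(J_1\times0)+2\#H_2(0\times J_2)$. It follows that $\Theta'\cdot\varphi_*B\ge2M>c$, again a contradiction.
\end{proof}

We return to the setting of Section \ref{sec:sheets}. For the rest of this section $p\ge5$, the vector $a$ satisfies (A1) mod $p$, and $|\la|\le1$. A bar denotes reduction in $Y$.

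\begin{lem}\label{lem:reduce}
Let $P$ be a general point with $|u|\le1$ such that $\bar P$ is a smooth point of $\bar E_u$. Let $D\in\Lambda$ have degree $0$ on each component of $\bar E_u$. Then $\tau_D(P)$ reduces to $\bar P+D$.
\end{lem}

\begin{proof}
On $\bar E_u$ the line bundle $\cO(\bar P)\otimes D$ has $h^0=1$ and $h^1=0$. Its section lifts to $\Z_p$, and the lift vanishes at $\tau_D(P)$.
\end{proof}

\begin{lem}\label{lem:regular}
If $p^2$ divides neither $\Delta_3(\la)$ nor $\Delta_4(\la)$, every point of $\cD$ reduces to a smooth point of the affine surface $w^2=f(u,v)$.
\end{lem}

\begin{proof}
Suppose that $w\equiv f_u\equiv f_v\equiv0\bmod p$. We have $f_u=F_t+vF_x$ and $f_v=F_t+uF_x$, and the quartic is smooth mod $p$. So $u\equiv v$. Hence $g(u^2)=f(u,u)\equiv f(u,v)\equiv0\bmod p^2$, and $2ug'(u^2)\equiv0\bmod p$. If $p\mid u$, then $p^2\mid g(0)$. Otherwise $p\mid g'(u^2)$, and $p^2$ divides the discriminant of $g$.
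\end{proof}

\begin{prop}\label{prop:escape}
There is an absolute constant $N\ge7$ with the following property. Suppose that $p>N$, that $a$ is $N$-admissible mod $p$, and that $p^2$ divides neither $\Delta_3(\la)$ nor $\Delta_4(\la)$. Then every general point of $\cD$ is carried into $\cB$ by some element of $\Gamma_0$.
\end{prop}

\begin{proof}
Since $\sigma$ preserves $\cD$ and $\tau_D$ preserves $u$, a point that leaves $\cD$ under a sequence of these maps first does so by entering $\cB$. Suppose then that the $\Gamma_0$-orbit of a general point stays in $\cD$. Let $O$ be its reduction, and let $\cU=u(O)=v(O)\subset\F_p$. By Lemma \ref{lem:reduce}, if $O$ contains a smooth point of $\bar E_u$, it contains its whole coset under $H_u$. Put $n=\#\cU$.

A smooth point of $w^2=f(u,v)$ is smooth on at least one of the two fibres through it. By Lemma \ref{lem:regular} and the symmetry $\sigma$, the set $O$ therefore contains a smooth point of some $\bar E_u$. As $v$ has degree $2$ on $\bar E_u$, (A4) gives $n>N/2$. So we may assume that $n$ exceeds any given absolute constant.

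By Lemma \ref{lem:few-small}, at least half of the $u\in\cU$ have a smooth fibre and satisfy $\#H_u\gg n^{7/9}$. These also satisfy $\#H_u\le2n$. The map $v$ on $\bar E_u$ is branched at the roots of $f(u,\cdot)$, so each fibre shares a branch point with at most $12$ others. We can thus find $M\gg n^{7/9}$ and $k\gg n/\log n$ values $u\in\cU$ with smooth fibres, pairwise disjoint branch loci, and $M\le\#H_u\le2M$.

For each of them choose a coset $\Xi_u\subset O$ of $H_u$, and let $\nu(u,u')$ be the number in Lemma \ref{lem:cosets}. The union of these cosets has $S\ge kM$ points, and $v$ maps it into $\cU$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:cs}
\frac{S^2}{n}\le2S+\sum_{u\ne u'}\nu(u,u').
\end{equation}
Part (2) of Lemma \ref{lem:cosets} now gives
$$\frac1n\ll\frac1{kM}+\frac1{M^{4/3}}+\frac1p\ll\frac1{n^{28/27}}+\frac1p.$$
If $N$ is large enough, it follows that $n\gg p$. Then $M\gg p^{7/9}$, and part (1) of Lemma \ref{lem:cosets} in (\ref{eqn:cs}) gives
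$$\frac1n\le\frac2{kM}+\frac1p+O\Big(\frac{\sqrt p}{M^2}\Big)=\frac1p+O(p^{-19/18}).$$
So $\cU$ omits only $O(p^{17/18})$ elements of $\F_p$. By Lemma \ref{lem:many-full} it contains some $u$ with $\bar E_u$ smooth and $H_u=\bar E_u(\F_p)$. Then $O$ contains the point $q$ of this fibre. This is impossible, since points of $\cD$ have affine reduction.
\end{proof}

\section{Multiple places}

Fix $N$ as in Proposition \ref{prop:escape}, and put $\Phi=N!\,\Phi_N$. Let $a\in\Z^4$ satisfy (\ref{eqn:cong}) and $\Phi(a)\ne0$. We first dispose of the real fibres.

\begin{lem}\label{lem:real}
There is $\la_0<0$, depending on $a$, such that if $\la<\la_0$ then $E_u(\R)$ is connected for every $u\in\R$ with $E_u$ smooth.
\end{lem}

\begin{proof}
For $|t|\ge t_0$, with $t_0$ large, the real curve $F=0$ is the graph of a convergent Puiseux series $x=\phi(t)\sim-(t^4/4)^{1/3}$, and $t\phi'-\phi<0$. The rest of the real curve is compact.

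Put $m=u^2-\la$. If $-\la$ is large, then for all $u$ the line $x=ut-m$ passes below the compact part, and $F(0,-m)<0$. The function $(\phi(t)+m)/t$ is strictly monotonic on each of the half-lines $\pm t\ge t_0$. So the monic quartic $F(t,ut-m)$ has exactly one positive and one negative root, and $E_u(\R)$ is connected.
\end{proof}

Theorem \ref{thm:main} has two parts: a criterion for density, and a count of the $\la$ that meet it. The criterion is the following.

\begin{thm}\label{thm:criterion}
Let $\la=m/n$ be in lowest terms, and suppose that
\begin{enumerate}
\item $\la<\la_0$;
\item $n$ is squarefree and divisible by every prime that divides $\Phi(a)$;
\item for $p\nmid n$, neither $\Delta_3(\la)$ nor $\Delta_4(\la)$ is divisible by $p^2$.
\end{enumerate}
Then $X=X_\la$ is a K3 surface, and the orbit $\Gamma o_0\subset X(\Q)$ is dense in $X(\Ad)$.
\end{thm}

The surface is K3 by (A2) and Proposition \ref{prop:k3}. We prove density by adding one place at a time.

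\begin{nota}
Let $\Sigma$ be a finite set of primes, and let $p\notin\Sigma$ be a prime or $\infty$. Put $X_\Sigma=\prod_{\ell\in\Sigma}X(\Q_\ell)$ and $C_\Sigma=\prod_{\ell\in\Sigma}C(\Q_\ell)$. Let $Z$ be the closure of $\Gamma o_0$ in $X_\Sigma\times X(\Q_p)$. For $o\in X_\Sigma$ put
$$Z(o)=\{P\in X(\Q_p):(o,P)\in Z\}.$$
This set is closed, and $Z(\gamma o)=\gamma Z(o)$ for $\gamma\in\Gamma$.
\end{nota}

The orbit $\Gamma o_0$ contains $C(\Q)$, and so by Lemma \ref{lem:C} it contains all rational points of the section $q$. This section passes through $o_0$. By weak approximation on $\P^1$,
\begin{equation}\label{eqn:start}
q(\Q_p)\subset Z(o_0).
\end{equation}

\begin{lem}\label{lem:saturate}
Let $p$ be a prime and $o\in C_\Sigma$. Then $Z(o)$ contains every sheet or $v$-sheet that it meets.
\end{lem}

\begin{proof}
Applying $\sigma$ reduces us to sheets. Let $P\in Z(o)$ lie on a sheet and let $D\in\Lambda$. Choose integers $n_i$ that tend to $1$ in $\Z_p$ and to $0$ in $\Z_\ell$ for all $\ell\in\Sigma$. Then $\tau_D^{n_i}(o)\to o$ by Lemma \ref{lem:C}, and $\tau_D^{n_i}(P)\to\tau_D(P)$ by Lemma \ref{lem:sheets}. So $\tau_D(P)\in Z(o)$. These points are dense in the sheet.
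\end{proof}

\begin{lem}\label{lem:boundary}
If $p$ is a prime, then $\cB\cup\cC\subset Z(o_0)$ and $\cA\cup\cC\subset Z(o_\infty)$.
\end{lem}

\begin{proof}
The section $q$ meets every sheet $E_u[C]$. By (\ref{eqn:start}) and Lemma \ref{lem:saturate}, all these sheets lie in $Z(o_0)$. By Lemma \ref{lem:cover} and the density of general points, $Z(o_0)$ contains all points with $1<|u|\le|v|<\infty$.

By Lemma \ref{lem:cover} again, every $v$-sheet of type $C$ contains such a point, and so lies in $Z(o_0)$. These $v$-sheets cover the general points with $1<|v|\le|u|$. Thus $\cC\subset Z(o_0)$.

The automorphisms $\sigma\kappa\sigma$ and $\iota$ preserve the fibre $v=\infty$, so they fix its triple point $o_0$ and preserve $Z(o_0)$. The first takes the $v$-sheets of type $C$ to those of type $A'$, and the second takes these to those of type $A$. Hence $\cB\subset Z(o_0)$. The assertion about $o_\infty$ follows on applying $\sigma$.
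\end{proof}

\begin{lem}\label{lem:step}
We have $Z(o_0)=X(\Q_p)$ in each of the following cases:
\begin{enumerate}
\item[(1)] $p$ is a prime dividing $n$;
\item[(2)] $p$ is a prime, and no prime of $\Sigma\cup\{p\}$ divides $n$;
\item[(3)] $p=\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $\cD$ is empty by Lemma \ref{lem:cover}, so $\cA=\{|v|\le1\}$ is preserved by the $\sigma\tau_D\sigma$. It is preserved by the $\tau_D$ by Lemma \ref{lem:sheets}. Choose $\gamma\in\Gamma_1$ with $\gamma o_\infty=o_0$. Then $Z(o_0)=\gamma Z(o_\infty)\supset\gamma\cA=\cA$, and Lemma \ref{lem:boundary} supplies the rest.

(2) Neither $p$ nor any prime of $\Sigma$ divides $\Phi(a)$. So they all exceed $N$, and $a$ is $N$-admissible modulo each of them. Consider the closed set
$$\Omega=\{o\in C_\Sigma:\cB\subset Z(o)\}.$$
It contains $o_0$. It is invariant under the $\sigma\tau_D\sigma$, because these preserve $\cB$.

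By (A1) we can choose $r\in\{a_1,a_2\}$ with $b_r+r^2\not\equiv\la\bmod p$. Then the line $L_r$ does not lie in the slice $\bar E_r$, and meets it at $q'$. Since $h$ restricts to $2q+q'$, the class
$$D=3(L_r-h+2q)=3(L_r-K_0)-(K_d-K_0)-(K_e-K_0)-2(h-3q)$$
is trivial on $\bar E_r$. The set $\cB_r=\{P\in\cB:u\equiv r\bmod p\}$ consists of the points with $u\equiv r$ that reduce to $q$ or $q'$. So Lemma \ref{lem:reduce} shows that $\tau_D\cB_r=\cB_r$.

If $o\in\Omega$, it follows that $Z(\tau_D^{\pm1}o)$ contains $\cB_r$. This set meets every $v$-sheet of type $A$ or $A'$, so $\tau_D^{\pm1}o\in\Omega$ by Lemma \ref{lem:saturate}.

Thus $\Omega$ is invariant under $\theta\mapsto\theta\pm3r$ and $1/\theta\mapsto1/\theta\pm1$. As $3r$ is a unit at all primes of $\Sigma$, the corresponding matrices generate a dense subgroup of $\prod_{\ell\in\Sigma}\SL_2(\Z_\ell)$. This product is transitive on $C_\Sigma$, so $\Omega=C_\Sigma$.

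We have shown that $C_\Sigma\times\cB\subset Z$, and applying $\sigma$ gives $C_\Sigma\times\cA\subset Z$. Since $\Gamma_0$ preserves $C_\Sigma$, Proposition \ref{prop:escape} gives $C_\Sigma\times\cD\subset Z$. Finally $\cC\subset Z(o_0)$ by Lemma \ref{lem:boundary}.

(3) Let $u\in\R$ be transcendental, and let $D=h-3q$. By (A3), translation by $D$ has infinite order on $E_u(\R)$, which is a circle by Lemma \ref{lem:real}. By Lemma \ref{lem:C}, $\tau_D$ fixes $o_0$ and so preserves $Z(o_0)$. Now (\ref{eqn:start}) gives $E_u(\R)\subset Z(o_0)$, and these circles are dense in $X(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $\Gamma o_0$ is dense in $X_\Sigma$ and that $Z(o_0)=X(\Q_p)$. Then $Z$ contains $\Gamma o_0\times X(\Q_p)$, and so equals $X_\Sigma\times X(\Q_p)$. Given a finite set of places, we start from $\Sigma=\emptyset$. We add first the primes not dividing $n$, then those dividing $n$, and last the real place. Lemma \ref{lem:step} applies at every step.
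\end{proof}

For the count we use the squarefree sieve for binary forms, in the following form.

\begin{thm}[{\cite{greaves}}]\label{thm:greaves}
Let $G\in\Z[i,j]$ be a binary form with nonzero discriminant and $G(1,0)G(0,1)\ne0$, all of whose irreducible factors have degree at most $6$. Suppose that there is no prime whose square divides all values of $G$. Then $G(i,j)$ is squarefree for $\gg T^2$ pairs of integers $1\le i,j\le T$ as $T\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta\in\Z[\la]$ be a primitive squarefree polynomial with the same roots as $\Delta_3\Delta_4$. By (A1), each of $\Delta_3,\Delta_4$ divides $\Delta$ in $\Z[1/6][\la]$. Put $k=1+\deg\Delta\le8$. The form $G_0(m,n)=n^k\Delta(m/n)$ is divisible by $n$, has nonzero discriminant, and has irreducible factors of degree at most $4$.

Let $n_0$ be the product of the primes dividing $\Phi(a)$. Choose $m_0$ prime to $n_0$, with $m_0/n_0$ less than $\la_0$ and less than every real root of $\Delta$. Let $Q_0$ be the largest divisor of $G_0(m_0,n_0)$ composed of primes dividing $n_0$, and put $Q=n_0^2Q_0$. Set
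$$m=m_0(i+j)-Qj,\qquad n=n_0(i+j),\qquad G(i,j)=G_0(m,n)/Q_0.$$
Then $G$ is integral, and modulo $n_0^2$ it is a unit times $(i+j)^k$. If $p\nmid n_0$, then $p\ge11$ and $G$ is a nonzero form of degree at most $8$ mod $p$. So no prime divides all values of $G$, and Theorem \ref{thm:greaves} applies.

If $i,j>0$ and $G(i,j)$ is squarefree, then $i,j$ are coprime, and $i+j$ is squarefree and prime to $n_0$. It follows that $\la=m/n$ is in lowest terms and satisfies the three conditions of Theorem \ref{thm:criterion}. We obtain $\gg T^2$ distinct values of $\la$ of height $O(T)$, with constants depending on $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Fix $a$. We must show that only finitely many $X_\la$ lie in any one isomorphism class over $\CC$. For every $\la\in\CC$, the discriminant of the fibration $u$ is a polynomial of degree exactly $24-4=20$ in $u$. Its roots therefore vary continuously with $\la$.

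For all but finitely many $\la$ these roots are distinct. Indeed, a fibre other than $I_1$ requires either a singular point of (\ref{eqn:X}), and hence $\Delta_3(\la)\Delta_4(\la)=0$, or that $x=ut+\la-u^2$ be one of the finitely many flex lines and bitangents of $F=0$.

A complex K3 surface has finitely many elliptic fibrations up to automorphism \cite{sterk}, and an isomorphism between two of our fibrations must match their fibres of type $IV$. If infinitely many $X_\la$ were isomorphic, then infinitely many of the sets of roots would be affine images of one set of $20$ points. This is a constructible condition, so it would hold for all but finitely many $\la$. By continuity, for every $\la$ the roots would be all distinct or all equal. But at $\la=0$ there is a simple root by (A2), and there is a multiple root because $E_0$ contains the line $K_0$.
\end{proof}

\section{Appendix: Admissibility of general parameters}\label{app}

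We prove Proposition \ref{prop:admissible}. Conditions (A1), (A2) and (A4) define a constructible subset of affine $4$-space over $\Z[1/6]$, by Chevalley's theorem. For (A4), note that only finitely many sublattices of $\Lambda$ occur in the definition of $H_E$, and each has finitely many subgroups of index at most $N$.

On this subset (A3) is also constructible. By Lemma \ref{lem:heights} there are finitely many possible height pairings on $\Lambda$. Choose a nonzero null vector for each degenerate one. Then (A3) fails exactly when, for some $\la$, six times one of these vectors is trivial on the generic fibre.

A constructible set that contains the generic point contains a set $\Phi_N\ne0$. So it suffices to prove (A1)--(A4) over $\CC$ with $a_1,\dots,a_4$ algebraically independent, as we now assume.

\begin{lem}\label{lem:smooth}
The polynomials $R$ and $\Delta_3$ have distinct roots, $R$ is prime to $\alpha x+\beta$, and the quartic $F=0$ is smooth.
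\end{lem}

\begin{proof}
Each inequality may be checked at a specialization. Clearly $d\ne0$. At $a=(2,0,0,0)$ we have $d=0$, $e=1$, and $\alpha e+\beta=-2$. When $a_4=0$ we have $\alpha d+\beta=\beta=-s_3/4$ and
$$16\Delta_3(x)=(4x+a_1^2a_2^2)(4x+a_1^2a_3^2)(4x+a_2^2a_3^2).$$
This proves the assertions about polynomials. Since $F_t=4t(t^2+\alpha x+\beta)$, an affine singular point of the quartic would give a double root of $R$ or of $F(0,x)=\Delta_3(x)$. The one point at infinity is smooth because of the term $4x^3$.
\end{proof}

The slices $E_u$ lie over the tangent lines to the parabola $x=\la+t^2/4$. To put these parabolas in general position for all $\la$ at once, we use homogeneity.

\begin{rmk}\label{rem:scaling}
For $\nu\in\Q^*$, multiplying $t,x,y$ by $\nu^3,\nu^4,\nu^6$ identifies the cubic surfaces for $a$ and $\nu a$, together with their marked lines. There is also an automorphism of $\CC$ taking $a$ to $\nu a$. Consider any of the incidence properties below. If some parabola $x=\la+t^2/4$ has it, then for every $\nu$ so does some parabola $x=\la'+\nu^2t^2/4$. To exclude the property it is thus enough to show that the parabolas $x=\la+ct^2$ having it involve only finitely many $c$.
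\end{rmk}

Call a line $x=ut+m$ {\em special} if it is a flex line or a bitangent of $F=0$. Here a bitangent is a line on which $F$ is a square. There are finitely many special lines.

\begin{lem}\label{lem:parabola}
A parabola $x=\la+t^2/4$ has no affine point of contact of order $\ge3$ with $F=0$. It is not tangent to $F=0$ at an affine point where the tangent line is a bitangent. It is tangent to at most two special lines.
\end{lem}

\begin{proof}
We apply Remark \ref{rem:scaling} three times. Near a point of tangency with $x=\la+ct^2$, the quartic is a graph $x=\phi(t)$ with $\phi'=2ct$ at that point. Contact of order $\ge3$ also requires $\phi''=2c$, and so $\phi'=t\phi''$. This holds at only finitely many points, since the quartic is not a parabola, and each point determines $c$.

A point of tangency of a bitangent determines $c=\phi'/2t$ unless $t=0$. At a point $(0,x_0)$ of the quartic the tangent line is $x=x_0$. On it $F=t^2(t^2+2\alpha x_0+2\beta)$, which is not a square by Lemma \ref{lem:smooth}.

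The line $x=ut+m$ is tangent to $x=\la+ct^2$ when $m=\la-u^2/4c$. So two special tangent lines determine $c$, unless their slopes are $u$ and $-u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:admissible}]
(A1) The difference $b_{a_1}+a_1^2-b_{a_2}-a_2^2$ has quadratic part $a_1^2-a_2^2\ne0$. By Lemma \ref{lem:smooth}, it remains to treat $\Delta_4$. An affine change of variables takes the curve $g=0$ in the $(s,\la)$-plane to the smooth cubic $w^2+4R(x)=0$. So $\Delta_4$ defines the branch divisor of its degree $3$ projection to $\la$. A repeated root of $\Delta_4$ would thus give a triple root of $g$. This is a contact of order $\ge3$, which Lemma \ref{lem:parabola} excludes.

(A2) With $\varepsilon=(u-v)/2$, the surface (\ref{eqn:X}) is $w^2=F(t,\la+t^2/4-\varepsilon^2)$. It is singular only where $w=\varepsilon=0$ and the parabola is tangent to the quartic. There $F_x\ne0$ and the contact has order $2$, so the point is an ordinary double point. Such points correspond to double roots of the sextic $g(u^2)$. There are at most three, and they lie on different slices $E_u$.

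A slice is reducible only if it lies over a bitangent, and then it contains no singular point of the surface by Lemma \ref{lem:parabola}. So every fibre of $X_\la$ over finite $u$ has at most two components. The singular ones therefore have types $I_1,I_2,II,III$. At most $3+2$ of them are not of type $I_1$, and these contribute at most $15$ to the total Euler number $20$. Hence there is an $I_1$ fibre.

(A3) Let $0\ne D\in\Lambda$. Regard $D$ as a class on the blow-up of $Y$ at $q$, a del Pezzo surface of degree $2$ on which the slices are anticanonical. Blow up the two base points of a general anticanonical pencil. All fibres of the resulting elliptic surface are integral. If $D$ were trivial on the generic fibre, it would be a multiple of the fibre class. Intersecting with one of the two new exceptional curves would give $D=0$.

So the slices on which $D$ is trivial lie on a curve in the $(u,m)$-plane. This curve contains only finitely many of the parabolas $m=\la-u^2/4c$, and Remark \ref{rem:scaling} applies.

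(A4) We show that $H_E$ is infinite. The five singular fibres of the conic bundle in Lemma \ref{lem:lines} have two algebraically independent cross-ratios. So $Y$ cannot be defined over a field of transcendence degree at most $1$. Suppose that $H_E$ is finite. Then every class in $\Pic Y$ of degree $0$ on each component of $E$ is torsion on $E$.

If $E$ is irreducible, write $Y$ as the blow-up of $\P^2$ at six smooth points $p_i$ of a plane cubic isomorphic to $E$. Take a flex as origin. The $p_i-p_j$ and $3p_1$ are torsion, and so all the $p_i$ are. The cubic and its torsion points are defined over a field of transcendence degree at most $1$, a contradiction.

If $E$ is the union of a line $L$ and a conic, write $Y$ as a blow-up of $\P^2$ in which $L$ is the transform of the conic through $p_1,\dots,p_5$. The ten lines meeting $L$ are the exceptional curves over these five points and the transforms of the lines $p_6p_i$. They meet $E$ at smooth points on $L$, and the differences of these points are torsion in $\Pic^0E$, which is $\mathbb G_m$ or $\mathbb G_a$. In a suitable coordinate on $L$, all ten points are therefore algebraic. So we may take the plane conic, the points $p_1,\dots,p_5$, and the chords $p_6p_i$ to be defined over $\overline\Q$. Then so are $p_6$ and $Y$, again a contradiction.
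\end{proof}

\end{document}
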